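\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{defi}{\textbf{Definition}}[section]
\newtheorem{theo}[defi]{\textbf{Theorem}}
\newtheorem{lemma}[defi]{\textbf{Lemma}}
\newtheorem{prop}[defi]{\textbf{Proposition}}
\newtheorem{coro}[defi]{\textbf{Corollary}}

\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\CG}{\mathcal{CG}}
\newcommand{\Sys}{\mathcal{S}}
\newcommand{\Fam}{\mathcal{F}}

\title{Counting one-ended purely pseudo-Anosov subgroups\\ of a Mapping Class Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}{\bf Abstract. }
Let $\Sigma$ be a compact orientable surface. We prove that the one-ended purely pseudo-Anosov subgroups of $\MCG(\Sigma)$ that can be presented with at most $T$ relators of length three fall into at most $(CT)^{CT}$ conjugacy classes, where $C$ depends only on $\Sigma$. For closed surface subgroups of genus at most $g$, we obtain the bound $(Cg)^{2g}$. This makes the finiteness theorems of Bowditch and of Dahmani and Fujiwara quantitative. The second bound has the same form as the lower bound of Han, Rao and Wan, and answers a question of theirs. The proof uses a variant of Rips and Sela's cylinders, and a reduction of systems of equations in $\MCG(\Sigma)$ by induction on subsurfaces.
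\end{center}

Throughout, $\Sigma$ is a compact connected orientable surface, and $\Gamma=\MCG(\Sigma)$ is its Mapping Class Group (isotopies need not fix the boundary). We write $\CG(\Sigma)$ for the curve graph, and $\xi(\Sigma)$ for the complexity, that is, the number of curves in a pants decomposition. We assume $\xi(\Sigma)\geq 2$, since in the other cases $\Gamma$ is virtually free and has no one-ended subgroup.

\begin{defi}[Purely pseudo-Anosov, presentation length]
We call $G<\Gamma$ purely pseudo-Anosov when each non-trivial element of $G$ is pseudo-Anosov. For a finitely presented group $G$, we let $T(G)$ be the least number of relators in a finite presentation of $G$ whose relators all have length $3$.
\end{defi}

Bowditch \cite{B2} proved that $\Gamma$ contains only finitely many conjugacy classes of purely pseudo-Anosov copies of a closed surface group. Dahmani and Fujiwara \cite{DF}, and independently Bowditch \cite{B3}, extended this to every finitely presented one-ended group $G$. The main theorem of \cite{DF} provides a number $N=N(G,\Sigma)$ such that each copy has generators moving some curve by at most $N$, and a presentation on them with at most $N$ relators, of length at most $N$ (see also \cite{Ba} for surface groups). Finiteness then follows from \cite[Proposition 8.1]{B2}. These statements give no estimate for the number of classes.

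Kent and Leininger \cite{KL} have since constructed purely pseudo-Anosov surface subgroups. Using them, Han, Rao and Wan \cite[Corollary 1.2]{HRW} showed that, if $\Sigma$ is closed of genus at least $4$, the number of commensurability classes (hence of conjugacy classes) of such subgroups of genus at most $g$ is at least $(cg)^{2g}$, for some $c>0$ and all large $g$. They leave open whether there is an upper bound of the same order. For hyperbolic $3$-manifolds there is one, by Kahn and Markovi\'c \cite{KM} in the closed case (after Masters \cite{Mas}), and by \cite{HRW} in the cusped case.

We first strengthen the theorem of Dahmani and Fujiwara. A \emph{triangular complex} is a $2$-complex whose $2$-cells are attached along edge paths of length $3$. A map from its vertices to a graph is \emph{$C$-Lipschitz} if it sends adjacent vertices to vertices at distance at most $C$.

\begin{theo}\label{theo;linear}
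There is $C=C(\Sigma)$ such that every finitely presented one-ended purely pseudo-Anosov subgroup $G<\Gamma$ is the fundamental group of a triangular complex $K$, with at most $C\,T(G)$ cells, for which there is a $G$-equivariant $C$-Lipschitz map $\widetilde K^{(0)}\to\CG(\Sigma)$.
\end{theo}

Collapsing a maximal tree of $K$ shows that $N(G,\Sigma)$ can be taken linear in $T(G)$, with relators of length at most $3$. Our main results are the following two counts.

\begin{theo}\label{theo;count}
There is $C=C(\Sigma)$ such that, for all $T\geq1$, the finitely presented one-ended purely pseudo-Anosov subgroups $G<\Gamma$ with $T(G)\leq T$ fall into at most $(CT)^{CT}$ conjugacy classes.
\end{theo}

\begin{theo}\label{theo;surfaces}
There is $C=C(\Sigma)$ such that, for all $g\geq 2$, the purely pseudo-Anosov subgroups of $\Gamma$ isomorphic to the fundamental group of a closed orientable surface of genus between $2$ and $g$ fall into at most $(Cg)^{2g}$ conjugacy classes.
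\end{theo}

Let $n(T)$ and $s(g)$ be the numbers of classes in these two theorems. A surface group of genus $g$ has $T(G)\leq 4g-2$, so the lower bound of \cite{HRW} (which we use nowhere else) gives the order of growth of both.

\begin{coro}
If $\Sigma$ is closed of genus at least $4$, then $\log s(g)=2g\log g+O(g)$, and $\log n(T)/(T\log T)$ stays between two positive constants for large $T$.
\end{coro}

The strategy for Theorem \ref{theo;linear} is that of Delzant \cite{De} and of \cite{DF}: we pull back to a presentation complex a family of cylinders in the sense of Rips and Sela \cite{RS}. We need cylinders that are uniformly locally finite, and whose defect is bounded on average over the triangles. Section \ref{sec;cyl} constructs them from Bowditch's results on tight geodesics. Petyt, Spriano and Zalloum \cite{PSZ} have built, by other means, cylinders in curve graphs that are stable for all triangles outside boundedly many balls, but their definition does not ask for local finiteness. The idea of deriving linear bounds from stable cylinders is in Lazarovich's work on finite index subgroups \cite{La}, and that of summing exponentially small defects is in Mineyev's \cite{Mi}.

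Since $\CG(\Sigma)$ is locally infinite, Theorem \ref{theo;linear} does not yet allow one to count. The main step is Section \ref{sec;eq}, which replaces \cite[Proposition 8.1]{B2}. The triangles of $K$ give a system of equations whose unknowns are supported in proper subsurfaces. We lower the complexity of these subsurfaces one unit at a time, and each step multiplies the size of the system by a constant. This is in the spirit of Makanin--Razborov diagrams, and of Dahmani's reduction of equations to parabolic subgroups \cite{Da}. A feature of our setting is that the commutations between disjoint subsurfaces, which may be very numerous, must be left out of the count. At the end only free parameters remain. In Section \ref{sec;groups} we show that, for a one-ended group, they do not affect the conjugacy class.

Below, ``bounded'' means bounded in terms of $\Sigma$ and of the parameters named in the current statement, and never in terms of $G$. The letter $C$ denotes such a bound, and may change from line to line.

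\section{Cylinders with few singular simplices}\label{sec;cyl}

In this section $X$ is either the curve graph of a surface of complexity at least $2$, or a simplicial tree, and points of $X$ are vertices. By \cite{MM1}, there is an integer $\delta\geq1$ such that Gromov products satisfy $(x\cdot z)_v\geq\min\{(x\cdot y)_v,(y\cdot z)_v\}-\delta$. We write $B_r(x)$ for balls.

Any two points are joined by a \emph{tight} geodesic. The family of tight geodesics is stable under the Mapping Class Group, under reversal, and under taking subpaths \cite{MM2,B1}. In a tree we declare all geodesics tight, and the next statement is then obvious.

\begin{theo}[Bowditch {\cite[Theorem 1.2]{B1}}, see also \cite{We}]\label{theo;bowditch}
For each $r$ there are $k_1(r)$ and $K_1(r)$ with the following property. If $c$ lies on a geodesic $[a,b]$, at distance at least $k_1(r)$ from $a$ and $b$, then at most $K_1(r)$ points of $B_r(c)$ lie on tight geodesics from $B_r(a)$ to $B_r(b)$.
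\end{theo}

(In the references, the ball around $c$ has a fixed radius depending on $\delta$. The form above follows by using boundedly many such balls centered on $[a,b]$.)

Fix $\epsilon>0$ with $e^{2\epsilon\delta}\leq2$. Set $q_v(x,y)=e^{-\epsilon(x\cdot y)_v}$, and let $\rho_v(x,y)$ be the infimum of the sums $\sum_{i=1}^n q_v(x_{i-1},x_i)$ over all chains $x=x_0,\dots,x_n=y$ with $n\geq1$. Then $\rho_v$ is symmetric, satisfies the triangle inequality, and
\begin{equation}\label{eq;visual}
q_v/2\leq\rho_v\leq q_v .
\end{equation}
The left inequality is proved as for visual metrics, by induction on $n$. A chain of sum $S$ has a step such that the parts before and after it each have sum at most $S/2$. So $x$ and $y$ are joined by at most three steps with $q_v\leq S$, and hyperbolicity gives $q_v(x,y)\leq e^{2\epsilon\delta}S\leq 2S$.

\begin{defi}[$t$-Cylinders]
Let $\psi_v(x,y)$ be the infimum of $\rho_v(x,a)+\rho_v(y,b)$ over all tight geodesics $[a,b]$ that contain $v$. The $t$-cylinder of $x$ and $y$ is $Cyl_t(x,y)=\{v:\psi_v(x,y)<t\}$.
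\end{defi}

Cylinders are equivariant, symmetric in $x$ and $y$, and increase with $t$. By \eqref{eq;visual},
\begin{equation}\label{eq;lip}
|\psi_v(x,y)-\psi_v(x,z)|\leq e^{-\epsilon(y\cdot z)_v}.
\end{equation}

\begin{lemma}\label{lem;cyl}
There are $\eta>0$ and an integer $r$ such that, for all $t\in[\eta,2\eta]$ and all $x,y$:
\begin{itemize}
\item[(i)] $Cyl_t(x,y)$ lies in the $r$-neighborhood of any geodesic $[x,y]$, and is empty if $x=y$;
\item[(ii)] for each $n$, at most $r$ points of $Cyl_t(x,y)$ are at distance $n$ from $x$;
\item[(iii)] $Cyl_t(x,y)$ contains every point of a tight geodesic $[x,y]$ that is at distance at least $r$ from both $x$ and $y$.
\end{itemize}
\end{lemma}

{\it Proof. } Take $\eta=e^{-\epsilon\Lambda}/4$, for an integer $\Lambda>4\delta$ to be chosen. Let $v\in Cyl_{2\eta}(x,y)$ and $n=d(x,v)$. By \eqref{eq;visual}, $v$ lies on a tight geodesic $[a,b]$ with $(x\cdot a)_v>\Lambda$ and $(y\cdot b)_v>\Lambda$. In particular $x,y,a,b$ are at distance more than $\Lambda$ from $v$. Since $(a\cdot b)_v=0$, we get $(x\cdot y)_v\leq2\delta$. This gives $(i)$.

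Let $c$ parametrize $[x,y]$ by arc length, and be constant beyond its ends. Thinness of triangles gives $r_0$, depending only on $\delta$, such that $v$ is $r_0$-close to $c(n)$, and the two points of $[a,b]$ at distance $\Lambda$ from $v$ are $r_0$-close to $c(n-\Lambda)$ and $c(n+\Lambda)$. If $\Lambda\geq k_1(r_0)+4\delta$, Theorem \ref{theo;bowditch} leaves at most $K_1(r_0)$ possibilities for $v$. This gives $(ii)$.

Finally, a point as in $(iii)$ has $\psi_v(x,y)\leq q_v(x,x)+q_v(y,y)\leq2e^{-\epsilon r}$, which is less than $\eta$ for large $r$. $\square\smallskip$

By $(ii)$, a ball of radius $j$ contains at most $r(2j+1)$ points of a given cylinder. Put
$$V_t(x)=\{x\},\quad V_t(x,y)=Cyl_t(x,y)\cup\{x,y\},\quad V_t(x,y,z)=V_t(x,y)\cup V_t(y,z)\cup V_t(z,x).$$
We fix an even integer $R>r$, large enough in terms of $r$ and $\delta$ for the next lemma and for the last step of the proof of Theorem \ref{theo;linear}. Let $K_t(x)$, $K_t(x,y)$ and $K_t(x,y,z)$ be the finite simplicial complexes on these vertex sets whose simplices are the subsets with at most three elements and diameter at most $R$.

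\begin{lemma}\label{lem;rips}
For $t\in[\eta,2\eta]$, these complexes are connected and simply connected.
\end{lemma}

{\it Proof. } This is Rips's argument. By Lemma \ref{lem;cyl} the vertex set $V$ is $r'$-quasiconvex, with $r'=r'(r,\delta)$. Assume $R/2>r'+2\delta$, and fix $o\in V$. If $v\in V$ and $d(o,v)>R$, choose $v'\in V$ within $r'$ of the point of $[o,v]$ at distance $R/2$ from $v$. Then $v'$ is adjacent to $v$ and closer to $o$, so the complex is connected. Moreover, if $d(u,v)\leq R$ and $d(o,u)\leq d(o,v)$, then $d(u,v')\leq R/2+2\delta+r'\leq R$. So in an edge loop, a vertex $v$ farthest from $o$ can be replaced by $v'$. After finitely many such moves the loop lies in $B_R(o)$, where it is coned off by $o$. $\square$

\begin{defi}[Singular simplices]
A simplex of $K_t(x,y,z)$ is regular if it belongs to exactly two of $K_t(x,y)$, $K_t(y,z)$, $K_t(z,x)$, and its vertices are at distance more than $R$ from $x$, $y$ and $z$. Otherwise it is singular for the triple $(x,y,z)$.
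\end{defi}

\begin{theo}\label{theo;cylinders}
There is $C$ such that, for any family of $n$ triples of points of $X$, there is $t\in[\eta,2\eta]$ for which the sum over these triples of the number of singular simplices is at most $Cn$.
\end{theo}

\subsection{Proof of Theorem \ref{theo;cylinders}}

It is enough to bound, for a single triple $(x,y,z)$, the integral over $t\in[\eta,2\eta]$ of the number of singular simplices.

Let $m$ be a center of a geodesic triangle $(x,y,z)$. By thinness there is $r_1=r_1(\delta,r,R)$ with the following property. The points of the $r$-neighborhood of the triangle that lie outside $B_{r_1}(m)$ split into three \emph{legs}, one for each corner, at mutual distances more than $R$. A point $v$ in the leg of $x$ is at distance more than $r$ from $[y,z]$, and satisfies $(y\cdot z)_v\geq d(v,m)-r_1$; similarly for the other legs.

Call a point of $V_t(x,y,z)$ \emph{bad} in two cases: if it lies within $r_1$ of $m$ or within $R$ of a corner; or if it lies in the leg of a corner and belongs to exactly one of the two cylinders issuing from that corner. A simplex with no bad vertex lies in a single leg, say that of $x$. It belongs to $K_t(x,y)$ and $K_t(x,z)$ but not to $K_t(y,z)$, so it is regular. Each vertex lies in boundedly many simplices, so it suffices to count bad points.

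There are boundedly many of the first kind. By \eqref{eq;lip}, a point $v$ with $d(v,m)=j$ is of the second kind for a set of parameters $t$ of measure at most $e^{-\epsilon(j-r_1)}$. Such a point lies in one of the three $2\eta$-cylinders, which leaves at most $3r(2j+1)$ possibilities. The integral of the number of points of the second kind is therefore at most $\sum_j3r(2j+1)e^{-\epsilon(j-r_1)}$, which is finite. $\square$

\subsection{Filling}

\begin{prop}\label{prop;filling}
Let $W$ be a surface of complexity at least $1$. For each $D$ there is $C$ with the following property. Let $L$ be a connected graph with $n\geq1$ edges, and $f:L^{(0)}\to\CG(W)$ a $D$-Lipschitz map. Then $L$ is a subcomplex of a triangular complex $\widehat L$, with at most $Cn$ cells, such that every loop of $L$ is null-homotopic in $\widehat L$, and $f$ has a $C$-Lipschitz extension to $\widehat L^{(0)}$. If $L$ is a circle, $\widehat L$ can be taken to be a disc with boundary $L$.
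\end{prop}

{\it Proof. } The case of a circle is the linear isoperimetric inequality for hyperbolic spaces \cite[III.H.2]{BH}. The general statement is invariant under quasi-isometries of the target. In complexity $1$ the target is the Farey graph, which is quasi-isometric to a tree \cite{Man}. So we may take for target a graph $X$ as above.

Let $o$ be the image of some vertex of $L$. Apply Theorem \ref{theo;cylinders} to the triples $(o,f(a),f(b))$, where $ab$ runs over the edges of $L$. Let $K$ be the union of the complexes $K_t(o,f(a),f(b))$, their simplices being seen as subsets of $X$.

Suppose that a simplex $s$ of $K$ is singular for none of the triples, and lies in none of the $K_t(f(a),f(b))$. Then $s$ lies in some $K_t(o,f(a))$, and for each edge $ab$ it lies in both or neither of $K_t(o,f(a))$ and $K_t(o,f(b))$. As $L$ is connected, $s$ lies in $K_t(o,o)=\{o\}$. But $\{o\}$ is singular, a contradiction. Each $K_t(f(a),f(b))$ has bounded size, so $K$ has at most $Cn$ cells.

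Map each edge $ab$ to a simple path from $f(a)$ to $f(b)$ in $K_t(f(a),f(b))$. The resulting map $L\to K$ is trivial on $\pi_1$: join $o$ to each $f(a)$ inside $K_t(o,f(a))$, and use Lemma \ref{lem;rips}. We take for $\widehat L$ its mapping cylinder, in which the $n$ new polygons, of bounded perimeter, are triangulated by diagonals. $\square\smallskip$

There are at most $(CN)^{CN}$ triangular complexes with at most $N$ numbered cells. For surfaces we use a sharper, classical, count.

\begin{lemma}\label{lem;maps}
Up to orientation preserving homeomorphism, the closed oriented surface of genus $g\geq0$ has at most $6^{2N}(4g)^{2g}$ cell decompositions with at most $N$ edges and a marked oriented edge (with $0^0=1$).
\end{lemma}

{\it Proof. } Choose a maximal tree $\mathcal T$, and a maximal tree $\mathcal T^*$ of the dual graph that does not cross $\mathcal T$. Exactly $2g$ edges are neither in $\mathcal T$ nor crossed by $\mathcal T^*$. Together with $\mathcal T$ they form a graph with one face, in which the remaining edges are disjoint chords.

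Walk around $\mathcal T$ from the marked edge, and record which of five things is met: the first or the second side of an edge of $\mathcal T$; an end of one of the $2g$ edges; the first or the second end of a chord, in the order along the boundary of the face. This is a word of length at most $2N$ in five symbols. Together with the pairing of the $4g$ ends, it determines first $\mathcal T$, then the graph with one face, then the chords. $\square$

\section{Equations supported in subsurfaces}\label{sec;eq}

A \emph{domain} is the isotopy class of a connected essential subsurface $Y$ of $\Sigma$ that either has complexity at least $1$, or is an annulus around an essential non-peripheral curve. Its \emph{level} is $\xi(Y)$ in the first case, and $0$ in the second. It is \emph{proper} if $Y\neq\Sigma$. We write $\partial Y$ for the multicurve formed by its non-peripheral boundary components.

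We write $Y\subset W$ if $Y$ can be isotoped into $W$; this includes the annuli around $\partial W$. In that case $Y=W$, or $Y$ has smaller level than $W$. We write $Y\perp W$ if they can be made disjoint; thus $A\perp A$ for an annulus $A$. The \emph{pieces} of a multicurve are the annuli around its curves, and its complementary components other than pairs of pants.

Let $\Gamma_Y<\Gamma$ be generated by the Dehn twists about the curves contained in $Y$, including those of $\partial Y$. Let $F_Y<\Gamma$ be the subgroup that fixes each of these curves. It centralizes $\Gamma_Y$, and
$$Y\subset W\ \Rightarrow\ \Gamma_Y\subset\Gamma_W\text{ and }F_W\subset F_Y,\qquad\qquad Y\perp W\ \Rightarrow\ \Gamma_Y\subset F_W .$$
We use the following standard facts \cite[Chapters 3 and 4]{FM}. If $W$ is not an annulus, the quotient of $\Gamma_W$ by the twists about $\partial W$ is the pure Mapping Class Group of $W$. The product of the $\Gamma_Y$ over the pieces $Y$ of a multicurve has finite index in the stabilizer of the multicurve. For a proper domain $Z$, the product over the pieces $Y\perp Z$ of $\partial Z$ has finite index in $F_Z$. In particular, $\Gamma_ZF_Z$ has finite index in the stabilizer of $Z$.

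Fix a finite filling set of curves $\mu$. For $x,x'\in\Gamma$, let $d_Y(x,x')$ be the diameter of the subsurface projection of $x\mu\cup x'\mu$ to $\CG(Y)$ \cite[Section 2]{MM2}. It satisfies the triangle inequality, and $d_{cY}(cx,cx')=d_Y(x,x')$. The projections of a given finite set of curves have diameter bounded independently of $Y$, so $\sup_Yd_Y(1,c)<\infty$ for each $c\in\Gamma$. If $A$ is an annulus with twist $\tau$, then $d_A(x,\tau^nx)$ is within a bounded amount of $|n|$, and $\min_nd_A(x,\tau^nx')$ is bounded.

\begin{lemma}\label{lem;outside}
Given a domain $W$, the numbers $d_Y(1,u)$, for $u\in\Gamma_W$ and $Y\not\subset W$, are bounded.
\end{lemma}

{\it Proof. } Let $\nu$ consist of $\partial W$ and of finitely many curves that fill the complementary components of $W$. Then $u$ fixes each curve of $\nu$, and $\nu$ has non-empty projection to $Y$. The projections of $\mu\cup\nu$ and of $u\mu\cup\nu=u(\mu\cup\nu)$ both have bounded diameter. $\square\smallskip$

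Here is what we need from the theory of hierarchies. Markings are complete and clean.

\begin{theo}[Masur--Minsky {\cite[Sections 4--6]{MM2}}]\label{theo;MM}
Let $W$ be a surface of complexity at least $1$. There is $M$ such that any two markings $\nu,\nu'$ of $W$ are joined by a sequence of markings $\nu=\nu_0,\dots,\nu_m=\nu'$, with $1\leq m\leq M(d_W(\nu,\nu')+1)$, with the following properties. Consecutive terms share a base curve or differ by an elementary move. For every $i$ and every domain $Y$ of the surface $W$, one has $d_Y(\nu,\nu_i)\leq M(d_Y(\nu,\nu')+1)$.
\end{theo}

To get this form, resolve a hierarchy from $\nu$ to $\nu'$ into a path of markings. For each simplex of the main geodesic keep the first and the last marking lying over it, and keep the boundedly many moves from one simplex to the next. The inequality holds because such paths project to uniform unparametrized quasi-geodesics in every $\CG(Y)$.

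\begin{lemma}\label{lem;factor}
Let $H=\Gamma_W$ for a non-annular domain $W$ (respectively $H=F_Z$ for a proper domain $Z$). There are a finite set $E\subset H$, a finite set $\mathcal Y$ of domains strictly contained in $W$ (respectively, of domains $Y\perp Z$), and a constant $M$ with the following property. For each $u\in H$ there are $1=u_0,\dots,u_m=u$, with $m\leq M(d_W(1,u)+1)$ (respectively $m\leq M$), such that each $u_i^{-1}u_{i+1}$ lies in $E$ or in some $\Gamma_Y$ with $Y\in\mathcal Y$, and
\begin{equation}\label{eq;control}
d_Y(1,u_i)\leq M(d_Y(1,u)+1)\quad\text{for all $i$ and all domains $Y$ of $\Sigma$.}
\end{equation}
\end{lemma}

{\it Proof. } Let $Y_1,\dots,Y_s$ be distinct pieces of a multicurve, and assume that the list contains the boundary annuli of each of its members. We claim that any $h\in\Gamma_{Y_1}\cdots\Gamma_{Y_s}$ can be written $h_1\cdots h_s$, with $h_j\in\Gamma_{Y_j}$ and $d_Y(1,h_1\cdots h_j)\leq d_Y(1,h)+C$ for all $Y$ and $j$. Indeed, by transferring twists to the annular factors, we arrange that $d_A(1,h_j)$ is bounded whenever $A$ is a boundary annulus of a non-annular $Y_j$. By Lemma \ref{lem;outside}, $d_Y(h_1\cdots h_{j-1},h_1\cdots h_j)$ is then bounded, unless $Y=Y_j$ or $Y$ is non-peripheral in $Y_j$. Given $Y$, this exception occurs for at most one $j$, and the claim follows. It settles the case of $F_Z$.

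For $\Gamma_W$, fix a marking $\nu$ of $W$, and apply Theorem \ref{theo;MM} to $\nu$ and $u\nu$. There are finitely many $\Gamma_W$-orbits of markings. So we can choose $u_i\in\Gamma_W$ with $u_i^{-1}\nu_i$ in a fixed finite set, with $u_0=1$ and $u_m=u$. For $0<i<m$, multiply $u_i$ by twists about $\partial W$ so that $d_A(1,u_i)$ is bounded for each boundary annulus $A$ of $W$. Then \eqref{eq;control} holds for these annuli. It holds for the other $Y\subset W$ by Theorem \ref{theo;MM}, and for $Y\not\subset W$ by Lemma \ref{lem;outside}.

Each $u_i^{-1}u_{i+1}$ sends a member of a fixed finite set of markings and non-peripheral curves of $W$ to a member of the same set. Hence it equals $hc$, where $c$ is in a fixed finite set, and $h$ is in the product of the $\Gamma_Y$ over one of finitely many lists: the annuli of $\partial W$, or the pieces of $\partial W\cup\alpha$ contained in $W$, for $\alpha$ one of these curves. It remains to insert the points $u_ih_1\cdots h_j$ given by the claim. $\square$

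\subsection{Systems and placed solutions}

Fix a finite generating set of $\Gamma$, and a finite set $\mathcal D$ of representatives of the $\Gamma$-orbits of proper domains. A \emph{variable} is a symbol $v$ together with a \emph{support} $Y_v\in\mathcal D$. Its level is that of $Y_v$. A \emph{word} is a finite sequence of letters, each of which is some $v^{\pm1}$ or a \emph{constant}, that is, an element of $\Gamma$. Its \emph{size} is the number of its letters plus the total word length of its constants. Up to renaming the variables, there are finitely many words of each size.

\begin{defi}[Systems]
A system $\Sys$ is a finite set of variables together with a finite list of words in them, called equations. Its group $U(\Sys)$ is generated by $\Gamma$ and the variables, subject to the relations of $\Gamma$, the equations, and the relations
\begin{equation}\label{eq;comm}
[v,f]=1\quad(f\in F_{Y_v}),\qquad\qquad[v,cv'c^{-1}]=1\quad(c\in\Gamma,\ Y_v\perp cY_{v'}),
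\end{equation}
where $v=v'$ is allowed. A solution is a homomorphism $\sigma:U(\Sys)\to\Gamma$ that is the identity on constants and has $\sigma(v)\in\Gamma_{Y_v}$ for all $v$. A substitution $\theta:\Sys\to\Sys'$ is a homomorphism $U(\Sys)\to U(\Sys')$ that is the identity on constants.
\end{defi}

Any values $\sigma(v)\in\Gamma_{Y_v}$ that satisfy the equations define a solution, since \eqref{eq;comm} then holds automatically. A system has \emph{type} $(k,n,\ell)$ if it has at most $n$ equations, each of size at most $\ell$, and all the variables \emph{that occur in them} have level at most $k$. For $k=-1$ we ask that there be no equation. A system is \emph{quadratic} if each variable occurs in the list of equations exactly twice, or not at all.

For a domain $Z$, a \emph{$Z$-word} is a product of constants from $\Gamma_Z$ and of blocks $cv^{\pm1}c^{-1}$ with $cY_v\subset Z$. A \emph{$Z^\perp$-word} is a product of constants from $F_Z$ and of blocks $cv^{\pm1}c^{-1}$ with $cY_v\perp Z$. Their values lie in $\Gamma_Z$ and in $F_Z$ respectively.

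Given values $\sigma$, a word $w$ can be \emph{read from} any point $x\in\Gamma$. The \emph{position} of an occurrence $w=w'vw''$ is $z=x\sigma(w')$, and that of an occurrence $w=w'v^{-1}w''$ is $z=x\sigma(w'v^{-1})$. The \emph{domain} of the occurrence is $zY_v$. Reading $w^{-1}$ from $x\sigma(w)$ gives the same positions.

\begin{lemma}[Properties of words]\label{lem;words}
\begin{itemize}
\item[(i)] In $U(\Sys)$, $Z$-words commute with $Z^\perp$-words. Hence the relations \eqref{eq;comm} still hold when each variable $v$ is replaced by a $Y_v$-word.
\item[(ii)] Let $w$ be a $Z$-word and $f\in F_Z$, or let $w$ be a $Z^\perp$-word and $f\in\Gamma_Z$. Then reading $w$ from $x$ or from $xf$ gives the same coset $zF_{Y_v}$ for each occurrence of a variable $v$.
\item[(iii)] If $w$ is read from $x$, and $Y$ is contained in the domain of none of its occurrences, then $d_Y(x,x\sigma(w))$ is bounded in terms of the size of $w$.
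\end{itemize}
\end{lemma}

{\it Proof. } By \eqref{eq;comm}, a block $cvc^{-1}$ commutes with $F_{cY_v}$, and with each block $c'v'c'^{-1}$ such that $c'Y_{v'}\perp cY_v$. The group $F_{cY_v}$ contains $F_Z$ if $cY_v\subset Z$, and contains $\Gamma_Z$ if $cY_v\perp Z$. This proves the first assertion of $(i)$. For the second, note that if $Y_v\perp cY_{v'}$, the conjugate by $c$ of a $Y_{v'}$-word is equal to a $Y_v^\perp$-word.

In $(ii)$, an occurrence in a block $cv^{\pm1}c^{-1}$ has position $z=xuc$, where $u$ commutes with $f$. Its new position is $z(c^{-1}fc)$, and $c^{-1}fc\in F_{Y_v}$. For $(iii)$, apply Lemma \ref{lem;outside} to each occurrence. $\square\smallskip$

Now let $G<\Gamma$ be purely pseudo-Anosov. It acts freely on proper domains. We can therefore choose, for each proper domain $Y$, an element $y_Y\in\Gamma$ with $y_Y^{-1}Y\in\mathcal D$, in such a way that $y_{\gamma Y}=\gamma y_Y$ for all $\gamma\in G$. This is the only property of $G$ used in this section.

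\begin{defi}[Placed solutions]
A place for a variable $v$ is a double coset $G\,y_Y\lambda_vF_{Y_v}$, where $y_YY_v=Y$ and $\lambda_v\in\Gamma_{Y_v}$; the choice of $\lambda_v$ is part of the data. A solution is $G$-placed if one can assign a place to each variable occurring in the equations, and a starting point to each equation, so that the position of every occurrence lies in the place of its variable.
\end{defi}

In a placed solution, an occurrence of $v$ with domain $Y$ has its position in $y_Y\lambda_vF_{Y_v}$. The next lemma is our source of variables.

\begin{lemma}\label{lem;connect}
Let $H=\Gamma_W$ for a domain $W$ (respectively $H=F_Z$ for a proper domain $Z$), and let $D\geq0$. There is $C$ with the following property. Let $0\leq k\leq\xi(\Sigma)$, and let $\Fam$ be a set of proper domains of level $k$. Let $x\in\Gamma$ and $u\in H$ satisfy $d_Y(x,xu)\leq D$ for every $Y\notin\Fam$ of level at least $k$.

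Then there is a $W$-word (respectively a $Z^\perp$-word) of size at most $C$, in new variables that each occur once, and there are values and places for these variables, such that the word has value $u$ and, when it is read from $x$, each occurrence lies in its place and has a domain that is in $\Fam$ or of level less than $k$.
\end{lemma}

{\it Proof. } For $\Gamma_W$ we argue by induction on the level of $W$. Suppose first that $xW\in\Fam$, or that $W$ has level less than $k$. Take a variable $v$ whose support is in the orbit of $W$. The elements that send $Y_v$ to $W$ form finitely many left cosets of $\Gamma_{Y_v}F_{Y_v}$. Fix representatives, and let $c$ represent the coset of $x^{-1}y_{xW}$. We take the word $cvc^{-1}$, with $\sigma(v)=c^{-1}uc$. The position $xc$ lies in $y_{xW}\Gamma_{Y_v}F_{Y_v}$, hence in a place.

Otherwise $d_W(1,u)\leq D$. If $W$ is an annulus, $u$ is a bounded power of the twist, and we take the constant $u$. If not, Lemma \ref{lem;factor} gives $u_0,\dots,u_m$ with $m$ bounded. By \eqref{eq;control}, each pair $(xu_i,xu_{i+1})$ satisfies the hypothesis, with $2M(D+1)$ in place of $D$. We keep the steps in $E$ as constants, and apply the induction hypothesis to the others. The case of $F_Z$ follows from Lemma \ref{lem;factor} in the same way. $\square$

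\begin{theo}\label{theo;descent}
For each $\ell$ there is $C$ with the following property. Let $\Sys$ be a system of type $(k,n,\ell)$, with $0\leq k<\xi(\Sigma)$ and $n\geq1$. There is a family of at most $(Cn)^{Cn}$ substitutions $\theta:\Sys\to\Sys'$, into systems of type $(k-1,Cn,C)$, such that, for every purely pseudo-Anosov $G$, every $G$-placed solution of $\Sys$ equals $\sigma'\circ\theta$ for some $\theta$ in the family and some $G$-placed solution $\sigma'$ of $\Sys'$.

If $\Sys$ is quadratic, one can take a family of at most $C^n$ substitutions, into quadratic systems.
\end{theo}

Note that the family does not depend on $G$. The words $\theta(v)$ may be long; only the number of substitutions, and the size of the equations, are controlled.

\subsection{Proof of Theorem \ref{theo;descent}}

Let $\sigma$ be a placed solution of $\Sys$. We build $\theta$ and $\sigma'$ from it, and count the possible outcomes along the way. The first task is to separate the domains of level $k$ from one another.

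Call an equation \emph{pure} if it has the form $v_1^{e_1}\beta_1\cdots v_m^{e_m}\beta_m$, with $m\geq1$ and $e_i=\pm1$, where the $v_i$ have the same support $Z$, of level $k$, and the $\beta_i$ are $Z$-words in variables of level less than $k$. If $k\geq1$, we also ask that there be a domain $Y$ such that the position of each $v_i^{e_i}$ is exactly $y_Y\lambda_{v_i}$.

\begin{lemma}\label{lem;split}
An equation $w$ of size at most $\ell$, in variables of level at most $k$, can be replaced by boundedly many equations of bounded size, in its variables and new ones, so that:
\begin{itemize}
\item[(i)] $w$ follows from the new equations and \eqref{eq;comm};
\item[(ii)] $\sigma$ extends to a placed solution, in which the old variables keep their places;
\item[(iii)] each new equation is pure, or involves only variables of level less than $k$;
\item[(iv)] each old variable occurs as many times as before, and each new variable occurs twice.
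\end{itemize}
\end{lemma}

{\it Proof. } Let $\Fam$ be the set of domains of level $k$ of the occurrences in $w$. We argue by induction on its cardinality, which is at most $\ell$. If it is empty there is nothing to do. Otherwise pick $Y\in\Fam$, and put $Z=y_Y^{-1}Y$. After a cyclic permutation, with the corresponding change of starting point,
$$w=v_1^{e_1}w_1\cdots v_m^{e_m}w_m,$$
where the $v_i^{e_i}$ are the occurrences with domain $Y$. Indices are taken modulo $m$. Let $a_i$ and $b_i$ be the points of $\Gamma$ reached just before and just after $v_i^{e_i}$, so that $\sigma(w_i)=b_i^{-1}a_{i+1}$. By Lemma \ref{lem;words}$(iii)$,
\begin{equation}\label{eq;excursion}
d_{Y'}(b_i,a_{i+1})\text{ is bounded, for every }Y'\notin\Fam\setminus\{Y\}\text{ of level at least }k.
\end{equation}
In particular $d_Z(1,\sigma(w_i))$ is bounded.

{\it Claim: } There are $f_1,\dots,f_m\in F_Z$ such that each $u_i=f_i\,\sigma(w_i)f_{i+1}^{-1}$ lies in $\Gamma_Z$, and $d_Z(1,u_i)$ is bounded.

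If $k\geq1$, define $f_i$ by writing the position of $v_i^{e_i}$ as $y_Y\lambda_{v_i}f_i$. Then $a_if_i^{-1}$ and $b_if_i^{-1}$ lie in $y_Y\Gamma_Z$ for all $i$, so $u_i\in\Gamma_Z$. Since $F_Z$ acts trivially on $\CG(Z)$, we have $d_Z(1,u_i)=d_Z(1,\sigma(w_i))$.

If $k=0$, then $F_Z$ is the stabilizer of $Z$. It contains each $\sigma(w_i)$, and $\Gamma_Z$ is central in it. Take $f_i=\sigma(w_1\cdots w_{i-1})$ for $1\leq i\leq m$. Then $u_i=1$ for $i<m$, and $u_m=\sigma(w_1\cdots w_m)$ lies in $\Gamma_Z$ because $\sigma(w)=1$. Moreover $d_Z(1,u_m)\leq\sum_id_Z(1,\sigma(w_i))$. This proves the claim.

We now have $\sigma(w_i)=u_i\,(f_i^{-1}f_{i+1})$, and we apply Lemma \ref{lem;connect} to both factors. By the claim and Lemma \ref{lem;outside}, $d_{Y'}(b_i,b_iu_i)$ is bounded for all $Y'$ of level at least $k$. So we get a $Z$-word $\beta_i$ with value $u_i$, read from $b_i$, in variables of level less than $k$. Using \eqref{eq;excursion} as well, we get a $Z^\perp$-word $\phi_i$ with value $f_i^{-1}f_{i+1}$, read from $b_iu_i$, whose domains are in $\Fam\setminus\{Y\}$ or of level less than $k$. Replace $w$ by the equations
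$$\beta_i\phi_iw_i^{-1}\quad(1\leq i\leq m),\qquad\quad v_1^{e_1}\beta_1\cdots v_m^{e_m}\beta_m,\qquad\quad\phi_1\cdots\phi_m .$$
Modulo the first $m$ of them and \eqref{eq;comm}, $w$ is the product of the last two, by Lemma \ref{lem;words}$(i)$. This gives $(i)$. The first $m$ equations and the last one hold for $\sigma$ by construction, hence so does the remaining one. Property $(iv)$ is clear.

For $(ii)$, read $\beta_i\phi_iw_i^{-1}$ from $b_i$. Read $v_1^{e_1}\beta_1\cdots v_m^{e_m}\beta_m$ from $x_0=a_1f_1^{-1}$. Then $v_i^{e_i}$ starts at $a_if_i^{-1}$, and $\beta_i$ starts at $b_if_i^{-1}\in x_0\Gamma_Z$. By Lemma \ref{lem;words}$(ii)$ all occurrences are in their places, and by the choice of the $f_i$ this equation is pure. Finally, read $\phi_1\cdots\phi_m$ from $a_1=x_0f_1$. Then $\phi_i$ starts at $x_0f_i\in b_iu_i\Gamma_Z$, and Lemma \ref{lem;words}$(ii)$ applies again.

Apart from the pure one, the new equations have all their domains of level $k$ in $\Fam\setminus\{Y\}$. We apply the induction hypothesis to each of them. $\square\smallskip$

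Apply the lemma to every equation of $\Sys$. We get a system $\Sys_1$ of type $(k,Cn,C)$, with a placed solution that we still call $\sigma$, and a substitution $\Sys\to\Sys_1$ that fixes the variables. If $\Sys$ is quadratic, so is $\Sys_1$. Up to the names of the new variables there are boundedly many outcomes for each equation, hence at most $C^n$ possibilities for $\Sys_1$. Let $\mathcal V$ be the set of variables of level $k$ that occur in equations of $\Sys_1$. They occur only in pure equations, and we now eliminate them.

\medskip
{\it The case $k\geq1$. } Form a graph $L$ with two vertices $v^-,v^+$ for each $v\in\mathcal V$. We think of the letter $v$ as going from $v^-$ to $v^+$, and of $v^{-1}$ as going back, but these letters are not edges of $L$. Instead, each subword $\beta_i$ of each pure equation gives an edge, labelled $\beta_i$, from the end of $v_i^{e_i}$ to the start of $v_{i+1}^{e_{i+1}}$. The graph $L$ depends only on $\Sys_1$, and has at most $Cn$ edges. The valence of $v^\pm$ is the number of occurrences of $v$. So if $\Sys_1$ is quadratic, $L$ is a union of circles.

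Put $\lambda(v^-)=\lambda_v$ and $\lambda(v^+)=\lambda_v\sigma(v)$. Let $L_j$ be a component of $L$, with $n_j$ edges. The pure equations that contribute to it have the same support $Z$, and their domains lie in a single $G$-orbit; let $Y$ be in this orbit. Since places are $G$-invariant, purity gives the following for each edge $ab$ of $L_j$:
\begin{itemize}
\item[$(*)$] its label is a $Z$-word of bounded size, in variables of level less than $k$, with value $\lambda(a)^{-1}\lambda(b)$; when it is read from $y_Y\lambda(a)$, its occurrences are in their places.
\end{itemize}
By Lemma \ref{lem;words}$(iii)$, $d_Z(\lambda(a),\lambda(b))$ is bounded. The group $\Gamma_Z$ acts coboundedly on $\CG(Z)$. So Proposition \ref{prop;filling} gives a triangular complex $\widehat L_j\supset L_j$, with at most $Cn_j$ cells, and an extension $\lambda:\widehat L_j^{(0)}\to\Gamma_Z$ for which $d_Z$ is bounded along edges. If $L_j$ is a circle, we take a disc. By Lemmas \ref{lem;outside} and \ref{lem;connect} (with $\Fam=\emptyset$), we can label each new edge by a word in new variables so that $(*)$ holds for it too.

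Define $\Sys'$ from $\Sys_1$ as follows. Delete the pure equations and the variables of $\mathcal V$. Add the variables of the new labels and, for each triangle of each $\widehat L_j$, the equation read along its boundary. Finally add, for each $j$, a variable $t_j$ with the support $Z$ of $L_j$, which occurs in no equation. Choose a vertex $o_j$ of $L_j$, and give $t_j$ the value $\lambda(o_j)$.

The system $\Sys'$ has type $(k-1,Cn,C)$. By $(*)$, the values define a placed solution $\sigma'$. If $\Sys_1$ is quadratic, so is $\Sys'$: the label of a boundary edge of a disc loses one appearance and gains one, and the label of an interior edge appears twice.

For each vertex $a$ of $L_j$, choose a path in $L_j$ from $o_j$ to $a$, and let $\omega(a)$ be $t_j$ followed by the label of this path. It is a $Z$-word with value $\lambda(a)$. Since loops of $L_j$ are null-homotopic in $\widehat L_j$, the label of each edge $ab$ of $L_j$ equals $\omega(a)^{-1}\omega(b)$ in $U(\Sys')$. Send each $v\in\mathcal V$ to $\omega(v^-)^{-1}\omega(v^+)$, and fix the other variables. This respects \eqref{eq;comm} by Lemma \ref{lem;words}$(i)$, and each pure equation becomes a telescoping product. So it defines a substitution $\Sys_1\to\Sys'$, whose composition with $\sigma'$ is $\sigma$.

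The vertices $o_j$ and the paths can be chosen in terms of $\Sys_1$ alone. The substitution is then determined by $\Sys_1$, the complexes $\widehat L_j$, and the labels of their new edges. There are at most $(Cn)^{Cn}$ choices for the complexes, and $C^n$ for the labels. In the quadratic case, cap each disc with one more face and apply Lemma \ref{lem;maps} in genus $0$: there are at most $C^{n_j}$ choices for $\widehat L_j$. Altogether this leaves at most $C^n$ substitutions.

\medskip
{\it The case $k=0$. } The equations that are not pure have no variables. They hold in $\Gamma$, and we delete them. For each annulus $Z\in\mathcal D$, with twist $\tau$, write $\sigma(v)=\tau^{p_v}$ for the $v\in\mathcal V$ with support $Z$. The pure equations with support $Z$ form an affine system in the integers $p_v$. Its set of integer solutions is non-empty, so it equals $p^0+\mathbb Zp^1+\dots+\mathbb Zp^s$, for vectors $p^j$ that we choose in terms of $\Sys_1$ alone. Take new variables $t_1,\dots,t_s$ with support $Z$, and send
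$$v\mapsto\tau^{p^0_v}\,t_1^{p^1_v}\cdots t_s^{p^s_v}.$$
By \eqref{eq;comm}, the $t_j$ commute with each other and with $\tau$, so the pure equations are satisfied. Fixing the variables outside $\mathcal V$, we get a single substitution into a system without equations, and $\sigma$ factors through it. $\square$

\section{Purely pseudo-Anosov subgroups}\label{sec;groups}

Here $X=\CG(\Sigma)$. We first find small complexes for our groups, then deal with the free parameters left by Theorem \ref{theo;descent}, and finally count.

\subsection{Proof of Theorem \ref{theo;linear}}

Let $\widetilde P$ be the Cayley complex of a presentation of $G$ with $T(G)$ relators of length $3$. Every edge lies in a triangle, since $G$ has no infinite cyclic free factor. Choose a generator $a\neq1$, and a point $p\in X$ that minimizes $d(p,ap)$. Send the vertex $\gamma\in G$ to $\gamma p$. Let $t$ be given by Theorem \ref{theo;cylinders} for representatives of the $T(G)$ orbits of triangles.

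Each cell $c$ of $\widetilde P$ now has a complex $K(c)$, namely $K_t$ of the images of its vertices, and $K(c')\subset K(c)$ when $c'$ is a face of $c$. Let $\widetilde K$ be the disjoint union of the $K(c)$, glued along these inclusions. A cell of $\widetilde K$ is thus an equivalence class of pairs $(c,s)$, with $s$ a simplex of $K(c)$, and all the pairs in a class have the same $s\subset X$. The obvious map $\widetilde K^{(0)}\to X$ is equivariant and $R$-Lipschitz. A non-empty finite set of curves has trivial stabilizer in $G$, so $G$ acts freely on the cells of $\widetilde K$.

The complex $\widetilde K$ is connected and simply connected. Indeed, by Lemma \ref{lem;rips} there is a map $\widetilde P\to\widetilde K$ that sends each cell $c$ into $K(c)$, and every point of $\widetilde K$ can be joined to its image. A loop of $\widetilde K$ is a concatenation of paths, possibly constant, in complexes $K(c)$, where of any two consecutive cells one is a face of the other. At each transition insert a detour, inside the complex of the smaller cell, to the image of a vertex of that cell. By Lemma \ref{lem;rips}, the loop is now homotopic to the image of a loop of $\widetilde P$, so it is null-homotopic.

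Thus $K=\widetilde K/G$ has fundamental group $G$. To bound its number of cells by $C\,T(G)$, we show that every class contains a pair $(\Delta,s)$ where $\Delta$ is a triangle for which $s$ is singular.

Suppose that some class does not, and let $E$ be the set of edges $e$ of $\widetilde P$ such that $(e,s)$ is in this class. By regularity, $E$ is non-empty, and each triangle has $0$ or $2$ sides in $E$, counted with multiplicity. Also $E$ is finite, because there are finitely many orbits of edges, each $K(e)$ is finite, and $s$ has trivial stabilizer. So $E$ is a finite cocycle modulo $2$ on the simply connected complex $\widetilde P$. It is the coboundary of a non-empty set of vertices, which we may take finite since $G$ is one-ended. If $\gamma$ is in this set, the line $(\gamma a^i)_{i\in\mathbb Z}$ contains two distinct edges of $E$.

A vertex of $s$ is therefore within $r$ of two distinct segments $\gamma a^i[p,ap]$, and at distance more than $R$ from their endpoints. In particular $d(p,ap)\geq2(R-r)$. By the choice of $p$, the concatenation of all these segments is a $d(p,ap)$-local geodesic. For large $R$, it is then a quasi-geodesic with constants depending only on $\delta$ \cite[III.H.1.13]{BH}. But it has a subpath of length at least $2(R-r)$ whose endpoints are $2r$-close. For large $R$ this is a contradiction. $\square$

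\subsection{Surface groups}

For Theorem \ref{theo;surfaces} we need $K$ to be a surface. The idea of shortening a graph on the surface by means of chords goes back to Ol'shanskii \cite{Ol}.

\begin{prop}\label{prop;surface}
If $G\simeq\pi_1(B)$, where $B$ is a closed orientable surface of genus $g\geq2$, the complex $K$ of Theorem \ref{theo;linear} can be taken homeomorphic to $B$, with at most $Cg$ cells.
\end{prop}

{\it Proof. } Call \emph{spine} a finite graph $\Theta\subset B$ whose complement is a disc, together with an equivariant map $f$ from the vertices of its preimage in $\widetilde B$ to $X$. The length of an edge is the distance between the images of the ends of a lift. Choose a spine of least total length. We may erase the vertices of valence $1$ or $2$, so that there are at most $6g-3$ edges. Extend $f$ equivariantly, sending edges to tight geodesics. Let $\Pi$ be the polygon obtained by cutting $B$ along $\Theta$, with a chosen lift to $\widetilde B$.

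We will show that the total length is at most $Cg$. This suffices: subdivide each edge of positive length into edges of length $1$, and fill $\partial\Pi$ with a disc by Proposition \ref{prop;filling}.

Call a point $u$ of a side $e$ of $\Pi$ \emph{deep} if $f(u)$ is a vertex at distance more than $R$ from both ends of $f(e)$. We have to count deep points. Triangulate $\Pi$ by diagonals, and let $t$ be given by Theorem \ref{theo;cylinders} for the resulting triples. Write $V_t(e)$ for the set associated to the ends of $f(e)$. By Lemma \ref{lem;cyl}, it contains the images of the deep points of $e$.

A point of $X$ that is singular for none of the triples lies in the sets $V_t$ of an even number of sides of each triangle, hence in $V_t(e)$ for an even number of sides $e$ of $\Pi$. So the deep points $u\in e$ such that $f(u)$ lies in no other $V_t(e')$ have singular images. These images are distinct, so there are at most $Cg$ such points. It remains to bound the number of the other deep points on each side.

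Let $u\in e$ be one of them. There is a point $u'$ on a side $e'\neq e$ such that $f(u')$ is a vertex within $r$ of $f(u)$. Add to $\Theta$ a chord of $\Pi$ from $u$ to $u'$. It has length at most $r$, and cuts $\Pi$ into two discs. Deleting a segment of $\Theta$ that borders both discs gives a spine again. By minimality, any such segment has length at most $r$.

Let $\gamma e$, with $\gamma\in G$, be the side paired with $e$. If $e'$ is not this side, then $\gamma e$ lies in one of the two discs. So one of the two halves into which $u$ cuts $e$ borders both discs, which is impossible since $R>r$. Hence $u'=\gamma u''$ with $u''\in e$. As $B$ is orientable, paired sides have opposite orientations in $\partial\Pi$, so the segment $[u,u'']$ of $e$ is a point or borders both discs. It follows that $d(f(u),\gamma f(u))\leq2r$.

An arc of $\Pi$ from an interior point of $e$ to its copy in $\gamma e$ projects to a simple closed curve that meets $\Theta$ once and represents $\gamma$. If this curve bounded a disc, the part of $\Theta$ inside it would be a tree, and $\Theta$ would have a vertex of valence $1$. So $\gamma\neq1$. Write $f(e)=[x,y]$. The powers of the Dehn twist of $B$ about this curve give new spines, in which the pair $(x,y)$ is replaced by $(x,\gamma^jy)$ and the other edges are unchanged. Thus $d(x,y)\leq d(x,\gamma^jy)$ for all $j\in\mathbb Z$.

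Let now $v,v'$ lie in this order on $[x,y]$, and be both moved at most $2r$ by $\gamma$. From $d(x,\gamma^jy)\leq d(x,v)+d(v,\gamma^jv')+d(v',y)$ we get $d(v,v')\leq d(v,\gamma^jv')$ for all $j$. The stable translation lengths of pseudo-Anosov elements on $X$ have a positive lower bound \cite{MM1,B1}. So the $\langle\gamma\rangle$-orbits of $v$ and $v'$ are uniform quasi-geodesics. They have the same ends, so their Hausdorff distance is bounded. Hence $d(v,v')$ is bounded, as required. $\square$

\subsection{Free parameters, and the count}

The next statement is a relative of the theorem that finitely generated purely loxodromic subgroups of right-angled Artin groups are free \cite{KMT}.

\begin{prop}\label{prop;rigid}
Let $\Sys$ be a system without equations, and $H<U(\Sys)$ a finitely generated one-ended subgroup. Assume that some solution $\sigma$ maps $H$ injectively onto a purely pseudo-Anosov subgroup. Then $H$ is conjugate into $\Gamma$. In particular $\sigma(H)$ is conjugate in $\Gamma$ to $\sigma_0(H)$, where $\sigma_0$ is the solution that sends every variable to $1$.
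\end{prop}

{\it Proof. } By \eqref{eq;comm}, $U(\Sys)=A\rtimes\Gamma$, where $A$ is a right-angled Artin group. It has a generator $cvc^{-1}$ for each variable $v$ and each coset $cF_{Y_v}$, and two distinct generators $cvc^{-1}$ and $c'v'c'^{-1}$ commute when $cY_v\perp c'Y_{v'}$. So $U(\Sys)$ acts on the universal cover of the Salvetti complex of $A$. This is a CAT(0) cube complex with vertex set $A$, and the vertex stabilizers are the conjugates of $\Gamma$.

Every hyperplane is a translate of one dual to an edge $(1,v)$. The stabilizer of the latter is generated by $F_{Y_v}$ and by the generators of $A$, other than $v$, that commute with $v$. Its image under $\sigma$ lies in $F_{Y_v}$, which contains no pseudo-Anosov element. Therefore $H$ acts freely on hyperplanes.

Fix a vertex $o$ and a finite generating set $S$ of $H$. Let $\mathcal H$ be the finite set of hyperplanes that separate $o$ from some $so$, $s\in S$. By freeness, a given hyperplane separates $ho$ from $hso$ for only finitely many pairs $(h,s)$. Since $H$ is one-ended, exactly one of its two half-spaces contains $ho$ for only finitely many $h$. Call this half-space \emph{small}. The family of small half-spaces is $H$-invariant.

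A small half-space that contains $o$ is bounded by a translate of a member of $\mathcal H$. So $o$ lies in finitely many small half-spaces. Let $o'$ be a vertex that lies in as few as possible, and suppose that it lies in one, $\mathfrak s$. Consider the first edge of a shortest edge path from $o'$ to the complement of $\mathfrak s$. As this complement is convex, the hyperplane dual to that edge separates it from $o'$. So $o'$ is on the small side of this hyperplane, and crossing the edge contradicts minimality. Hence $o'$ lies in no small half-space. It is the only such vertex, because distinct vertices are separated by a hyperplane. Thus $H$ fixes $o'$.

We have $H\subset u\Gamma u^{-1}$ for some $u\in U(\Sys)$. On this subgroup, $\sigma$ and $\sigma_0$ differ by the conjugation by $\sigma(u)\sigma_0(u)^{-1}$. $\square\smallskip$

Theorems \ref{theo;count} and \ref{theo;surfaces} now follow together.

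\smallskip
{\it Proof. } Let $G$ be one of the subgroups to be counted. Let $K$ and $f:\widetilde K^{(0)}\to X$ be given by Theorem \ref{theo;linear}, or by Proposition \ref{prop;surface} in the case of surface groups. Then $K$ has at most $n$ cells, where $n=CT$, respectively $n=Cg$. Since $G$ acts freely on $\widetilde K^{(0)}$, and $\Gamma$ acts coboundedly on $X$, there is an equivariant map $\hat f:\widetilde K^{(0)}\to\Gamma$ such that $\hat f(a)\mu$ is at bounded distance from $f(a)$. So $d_\Sigma(\hat f(a),\hat f(b))$ is bounded for each edge $ab$.

For each edge of $K$ choose a lift $ab$, and write $\hat f(a)^{-1}\hat f(b)=uc$, with $u\in\Gamma_\Sigma$ and $c$ in a fixed finite set of coset representatives. Apply Lemma \ref{lem;connect} to $u$, with $W=\Sigma$, $k=\xi(\Sigma)$, $\Fam=\emptyset$ and $x=\hat f(a)$. Label the edge by the resulting word, followed by $c$.

The boundaries of the triangles of $K$ give a system $\Sys$ of type $(\xi(\Sigma)-1,n,\ell)$, where $\ell$ depends only on $\Sigma$. It is quadratic if $K$ is a closed surface. The values of the variables form a solution $\sigma$. It is $G$-placed: read each triangle from the image under $\hat f$ of the first vertex of a lift. Reading labels along based loops gives a homomorphism $\iota:\pi_1(K)\to U(\Sys)$, and $\sigma\circ\iota$ is an isomorphism onto a conjugate of $G$.

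Apply Theorem \ref{theo;descent} $\xi(\Sigma)$ times. We get a substitution $\theta:\Sys\to\Sys'$ into a system without equations, and a solution $\sigma'$ with $\sigma=\sigma'\circ\theta$. Given $\Sys$, there are at most $(Cn)^{Cn}$ possibilities for $\theta$, and at most $C^n$ if $\Sys$ is quadratic. The group $H=\theta\iota(\pi_1(K))$ is mapped by $\sigma'$ isomorphically onto a conjugate of $G$. By Proposition \ref{prop;rigid}, $G$ is conjugate to
$$\sigma_0\,\theta\,\iota(\pi_1(K)).$$
The conjugacy class of this subgroup depends only on the complex $K$, the labels of its edges, and $\theta$.

Given $K$, there are at most $C^n$ choices of labels. In general there are at most $(Cn)^{Cn}$ choices for $K$, and Theorem \ref{theo;count} follows. For surfaces of genus at most $g$, Lemma \ref{lem;maps} leaves at most $g\,6^{2n}(4g)^{2g}$ choices for $K$. The total is then at most $C^g(4g)^{2g}$, and Theorem \ref{theo;surfaces} follows. $\square$

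\begin{thebibliography}{HRW}

\bibitem[Ba]{Ba} J. Barnard, {\it Bounding surface actions on hyperbolic spaces}, preprint (2007).

\bibitem[B1]{B1} B. Bowditch, {\it Tight geodesics in the curve complex}, Invent. Math. 171 (2008).

\bibitem[B2]{B2} B. Bowditch, {\it Atoroidal surface bundles over surfaces}, Geom. Funct. Anal. 19 (2009).

\bibitem[B3]{B3} B. Bowditch, {\it One-ended subgroups of mapping class groups}, Adv. Stud. Pure Math. 73 (2017).

\bibitem[BH]{BH} M. Bridson, A. Haefliger, {\it Metric spaces of non-positive curvature}, Springer (1999).

\bibitem[Da]{Da} F. Dahmani, {\it Existential questions in (relatively) hyperbolic groups}, Israel J. Math. 173 (2009).

\bibitem[DF]{DF} F. Dahmani, K. Fujiwara, {\it Copies of a one-ended group in a Mapping Class Group}, arXiv:0709.0797.

\bibitem[De]{De} T. Delzant, {\it L'image d'un groupe dans un groupe hyperbolique}, Comment. Math. Helv. 70 (1995).

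\bibitem[FM]{FM} B. Farb, D. Margalit, {\it A primer on mapping class groups}, Princeton University Press (2012).

\bibitem[HRW]{HRW} X. H. Han, Z. Rao, J. Wan, {\it Counting surface subgroups in cusped hyperbolic 3-manifolds}, arXiv:2602.20098.

\bibitem[KM]{KM} J. Kahn, V. Markovi\'c, {\it Counting essential surfaces in a closed hyperbolic three-manifold}, Geom. Topol. 16 (2012).

\bibitem[KL]{KL} A. Kent, C. Leininger, {\it Atoroidal surface bundles}, arXiv:2405.12067.

\bibitem[KMT]{KMT} T. Koberda, J. Mangahas, S. Taylor, {\it The geometry of purely loxodromic subgroups of right-angled Artin groups}, Trans. Amer. Math. Soc. 369 (2017).

\bibitem[La]{La} N. Lazarovich, {\it Volume vs.\ complexity of hyperbolic groups}, arXiv:2107.13250.

\bibitem[Man]{Man} J. Manning, {\it Geometry of pseudocharacters}, Geom. Topol. 9 (2005).

\bibitem[Mas]{Mas} J. Masters, {\it Counting immersed surfaces in hyperbolic 3-manifolds}, Algebr. Geom. Topol. 5 (2005).

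\bibitem[MM1]{MM1} H. Masur, Y. Minsky, {\it Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. 138 (1999).

\bibitem[MM2]{MM2} H. Masur, Y. Minsky, {\it Geometry of the complex of curves II: Hierarchical structure}, Geom. Funct. Anal. 10 (2000).

\bibitem[Mi]{Mi} I. Mineyev, {\it Straightening and bounded cohomology of hyperbolic groups}, Geom. Funct. Anal. 11 (2001).

\bibitem[Ol]{Ol} A. Ol'shanskii, {\it Homomorphism diagrams of surface groups}, Siberian Math. J. 30 (1989).

\bibitem[PSZ]{PSZ} H. Petyt, D. Spriano, A. Zalloum, {\it Stable cylinders and fine structures for hyperbolic groups and curve graphs}, arXiv:2501.13600.

\bibitem[RS]{RS} E. Rips, Z. Sela, {\it Canonical representatives and equations in hyperbolic groups}, Invent. Math. 120 (1995).

\bibitem[We]{We} R. Webb, {\it Combinatorics of tight geodesics and stable lengths}, Trans. Amer. Math. Soc. 367 (2015).

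\end{thebibliography}

\end{document}
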